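\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tcolorbox}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\Fh}{\widehat F}
\newcommand{\pr}{\operatorname{price}}
\newcommand{\dist}{\operatorname{dist}}
\tcbset{colback=white,colframe=green!45!black}

\title{\textbf{How Hard Is Non-Convex Optimization on a Bounded Domain under Heavy-Tailed Noise?}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many stochastic gradients are needed to find an $\varepsilon$-stationary point of a smooth non-convex function on a bounded domain? Fatkhullin, H\"ubler and Lan leave this open, with a gap between $\varepsilon^{-3}$ and $\varepsilon^{-4}$ even for SGD under bounded variance. In fixed dimension the question is also open without noise, where it goes back to Vavasis (1993). We study both questions on the $d$-dimensional cube, for arbitrary randomized algorithms. With exact values and gradients, we prove that the complexity is $\widetilde\Theta(\varepsilon^{-2d/(d+4)})$ for every $d\ge9$. With gradient noise of bounded $p$-th moment, $p\in(1,2]$, we determine the exponent of $1/\varepsilon$ for every $d\ge 5p/(p-1)+9$, up to an additive error that is always below $0.005$ and decays as $d^{-3}$. For bounded variance the exponent lies in $[3.417,3.420]$ when $d=19$, and it is $4-16/d+\mathcal O(d^{-2})$ as $d$ grows. The algorithm evaluates the objective on random fractals and then encloses a sublevel set. The lower bound hides a recursive system of valleys in the cube.
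\end{abstract}

\section{Introduction}
We consider the problem
\[
\min_{x\in\cX}F(x),\qquad \cX=[0,D]^d,
\]
where $F$ may be non-convex and $\nabla F$ is $L$-Lipschitz on $\cX$. The algorithm queries points of $\cX$ and receives a stochastic gradient computed from a fresh sample.

\begin{assumption}[$p$-BCM]\label{ass:noise}
For some $p\in(1,2]$ and all $x\in\cX$, the answer $g(x,\xi)$ satisfies
\[
\E\, g(x,\xi)=\nabla F(x),\qquad \E\|g(x,\xi)-\nabla F(x)\|^p\le\sigma^p .
\]
\end{assumption}

We write $q=p/(p-1)\ge2$. We also treat the \emph{exact oracle}, which returns $F(x)$ and $\nabla F(x)$. For it we set $q=0$ and read every $q$-th power as $1$.

Fatkhullin, H\"ubler and Lan \cite{FHL} give sharp guarantees for SGD under heavy-tailed noise. Their non-convex lower bound is tight when the diameter may grow like $1/\varepsilon$. For a fixed diameter and $p=2$ it gives only $\Omega(\varepsilon^{-3})$, against the upper bound $\mathcal O(\varepsilon^{-4})$ of \cite{GLZ}, and they list the optimal sample complexity as open. The exact-oracle problem in fixed dimension was introduced by Vavasis \cite{Vav}. It is understood for $d\le2$ and is posed as open for $d\ge3$ in \cite{BM,HZ}.

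\paragraph{Convergence criterion.} We use the stationarity measure of \cite{FHL}, with parameter $L$:
\[
\cS(x)=-2L\min_{y\in\cX}\Big\{\langle\nabla F(x),y-x\rangle+\tfrac L2\|y-x\|^2\Big\}.
\]
A point is \emph{$\varepsilon$-stationary} if $\cS(x)\le\varepsilon^2$. With the exact oracle this task is equivalent, up to a factor $2$ in $\varepsilon$, to finding an $\varepsilon$-KKT point as in \cite{Vav,BM,HZ}; see Lemma~\ref{lem:S}. Let $T(\varepsilon)$ be the least number of queries with which some randomized algorithm outputs an $\varepsilon$-stationary point, with probability at least $2/3$, on every instance.

Constants in $\mathcal O$, $\lesssim$ and $\asymp$ depend only on $d$ and $p$. A tilde also hides powers of $\log(LD/\varepsilon)$. Our exponents are defined by
\begin{equation}\label{eq:beta}
\frac1{\beta(t)}=\frac12+\frac{q+2}{d}-\frac{(q-1)_+(q+2t)}{2d(d-1)},\qquad
s=\frac{d-1}{d+2q+2},\qquad \beta_-=\beta(s),\quad\beta_+=\beta(1).
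\end{equation}

\begin{table}[ht]
\centering
\begin{tabular}{llccc}
\toprule
Oracle & Dimension & Earlier upper bound & Lower, Thm.~\ref{thm:lower} & Upper, Thm.~\ref{thm:upper}\\
\midrule
Exact & $d\ge9$ & $2(d-1)/(d+1)$ \cite{BM} & $2d/(d+4)$ & $2d/(d+4)$\\
$p=2$ & $d=19$ & $4$ \cite{GLZ} & $3.417$ & $3.420$\\
$p=2$ & $d=30$ & $4$ & $3.584$ & $3.585$\\
$p=2$ & $d=100$ & $4$ & $3.8525$ & $3.8526$\\
$p\in(1,2]$ & $d\ge5q+9$ & & $q+\beta_-$ & $q+\beta_+$\\
\bottomrule
\end{tabular}
\caption{Exponent of $1/\varepsilon$ in $T(\varepsilon)$ for fixed positive $L$, $D$ and $\sigma$.}
\end{table}

\paragraph{Contributions.} For $d\ge5q+9$ and small $\varepsilon$, and for $\sigma\ge LD$ in the stochastic case, we prove
\[
\widetilde\Omega\Big(\Big(\frac\sigma\varepsilon\Big)^{q}\Big(\frac{LD}\varepsilon\Big)^{\beta_-}\Big)\le T(\varepsilon)\le
\Ot\Big(\Big(\frac\sigma\varepsilon\Big)^{q}\Big(\frac{LD}\varepsilon\Big)^{\beta_+}\Big).
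\]

\textbf{Exact oracle.} Here $\beta_-=\beta_+=2d/(d+4)$. This settles Vavasis's problem for randomized algorithms, up to logarithms, in every dimension $d\ge9$. The upper bound improves on \cite{Vav,BM,HZ} for every $d\ge3$.

\textbf{Heavy-tailed noise.} Here the exponents are close but not equal. Since $s\ge5/7$ and $d(d-1)\ge(5q+8)^2\ge260(q-1)$,
\[
0<\beta_+-\beta_-\le\frac{4(q-1)(1-s)}{d(d-1)}<0.005 .
\]
The middle expression is of order $q^2/d^3$. For $p=2$ and every fixed $d\ge19$, the exponent asked for in \cite{FHL} therefore lies strictly between $3$ and $4$. It tends to $4$ as $d\to\infty$.

\section{Related Work}
\textbf{Dimension-free complexity.} On $\R^d$ with a bounded initial gap, the optimal dimension-free rates are $\varepsilon^{-2}$ for exact oracles \cite{CDHS}, $\varepsilon^{-4}$ under bounded variance \cite{ACD}, and $\varepsilon^{-q-2}$ under $p$-BCM \cite{ZKV,HFH,LZ}. The lower bounds use dimension polynomial in $1/\varepsilon$. The one-dimensional constructions of \cite{FHL} are specific to SGD. From \cite{ACD,ZKV} we borrow the idea of an oracle that reveals the informative part of a gradient only with small probability.

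\textbf{Fixed dimension.} Vavasis \cite{Vav} combined grid search with gradient descent to obtain the exponent $2d/(d+2)$. Bubeck and Mikulincer \cite{BM} obtained $(d-1)/2$ and $2(d-1)/(d+1)$ by trapping the gradient flow, and proved that $1/2$ is optimal for randomized algorithms when $d=2$. Hollender and Zampetakis \cite{HZ} removed a logarithm from the planar upper bound and treated unconstrained problems. See \cite{CBS} for $d=1$ and \cite{ZSS} for higher-order smoothness. Hidden paths are embedded in smooth functions in \cite{Vav,BM,FGHS}.

\textbf{Discrete local search.} Sampling at random before descending is due to Aldous \cite{Ald}, and matching lower bounds on grids appear in \cite{Zha}. Search by separators is due to \cite{LTT}. We also use the relation between percolation and capacity on trees \cite{Lyo}, in a form that we prove directly.

\section{Upper Bound}
\begin{tcolorbox}
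\begin{theorem}\label{thm:upper}
Let $d\ge\max\{2,q+1\}$ and $\varepsilon\le LD/2$. Under Assumption~\ref{ass:noise}, and also for the exact oracle,
\[
T(\varepsilon)=\Ot\Big(\Big(\frac{\sigma+LD}{\varepsilon}\Big)^{q}\Big(\frac{LD}{\varepsilon}\Big)^{\beta_+}\Big).
\]
\end{theorem}
\end{tcolorbox}

Rescale so that $L=\varepsilon=1$. The cube then has side $R=LD/\varepsilon$. Let $\bar\sigma$ be the rescaled noise level plus $R$. Let $V$ be the uniform grid on $\cX$ with $n=2^k\ge2$ points per side and mesh $h=R/(n-1)\asymp R^{\beta_+/2}$.

Splitting $V$ repeatedly into $2^d$ equal parts gives a tree of \emph{blocks} $Q$. Their sides $\ell(Q)\in\{1,2,4,\dots,n\}$ are counted in vertices. Two vertices are \emph{adjacent} if they differ by at most two grid steps in each coordinate. The \emph{shell} $\partial U$ consists of the vertices outside $U$ that are adjacent to a vertex of $U$. For $A\subseteq V$ define
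\[
\pr(A)=\sum_{Q\cap A\ne\emptyset}\ell(Q)^q,\qquad
\cH(A)=\min\Big\{\sum_i\ell(Q_i)^{d-q}:A\subseteq\bigcup_iQ_i\Big\}.
\]
Put $Y=h^{q+2}$, $M=n^d/Y$ and $u_0=M^{1/(d-q)}$. By \eqref{eq:beta}, $n^d\asymp Y^{2-(q-1)_+/(d-1)}$. It follows that
\begin{equation}\label{eq:balance}
M u_0^{(q-1)_+}\asymp Y,\qquad n^q\lesssim Y .
\end{equation}
For $q\ge2$, the second relation reduces to $(d-q)(d-q-1)\ge0$.

Before proving the theorem we establish four lemmas. The first explains the price.

\begin{lemma}[Evaluation]\label{lem:eval}
Normalize $F(0)=0$. There is a random function $\Fh:V\to\R$ such that $|\Fh-F|\le h^2$ on $V$ with probability at least $0.95$. It can be evaluated on any adaptively chosen set $A$ with $\Ot((\bar\sigma/h)^q\pr(A))$ queries.
\end{lemma}
\begin{proof}
For the exact oracle take $\Fh=F$. Otherwise let $v$ and $v^+$ be the coordinatewise smallest vertices of a block $Q$ and of its parent. For $z$ uniform on the segment between them, $\langle g(z,\xi),v-v^+\rangle$ has mean $F(v)-F(v^+)$. Its central $L^p$ norm is $\mathcal O(h\ell(Q)\bar\sigma)$, because $\nabla F$ varies by $\mathcal O(R)$ on $\cX$. By Lemma~\ref{lem:mom}, $\Ot((\bar\sigma\ell(Q)/h)^q)$ queries estimate this difference within $h^2/k$, except with probability $1/(40n^d)$.

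Define $\Fh$ at a vertex by summing these estimates along its path in the tree. There are at most $2n^d$ blocks. Each estimate uses its own samples and is computed at most once, so we may regard all of them as drawn in advance.
\end{proof}

From now on we condition on an accurate $\Fh$, and put $\eta=(2+d/8)h^2$.

\begin{lemma}[Descent]\label{lem:descent}
There is a procedure $\mathrm{Descend}(w)$, for $w\in V$, that uses $\Ot(\bar\sigma^qh^2)$ queries and, except with probability $1/(20(k+3))$, does one of the following:
\begin{itemize}
\item it returns a $1$-stationary point; or
\item it returns a vertex $w'$ with $\Fh(w')<\Fh(w)-\eta$, which is joined to $w$ by a chain of adjacent vertices on which $\Fh\le\Fh(w)+\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Start at $x=w$. At each step estimate $\nabla F(x)$ by a vector $g$ with error at most $0.1$, using Lemma~\ref{lem:mom} in each coordinate. In the notation of Lemma~\ref{lem:S}, stop if $\sqrt{\cS(x;g)}\le0.9$; then $\cS(x)\le1$. Otherwise move to $x^+=\Pi_\cX(x-g)$. For $t\in[0,1]$, smoothness and Lemma~\ref{lem:S} give
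\[
F(x+t(x^+-x))\le F(x)-t\big(\tfrac12\cS(x;g)-0.1\sqrt{\cS(x;g)}\big)\le F(x)-0.3\,t .
\]
After $\lceil7\eta\rceil$ steps, $F$ has decreased by more than $2\eta$, along a polygonal path on which $F\le F(w)$.

For $x\in\cX$ let $\nu(x)$ minimize $\Fh$ among the vertices within $\ell_\infty$-distance $h$ of $x$. Unbiased random rounding of $x$ to the grid has variance at most $dh^2/4$. So one of these vertices has $F\le F(x)+dh^2/8$, and
\[
\Fh(\nu(x))\le\Fh(w)+\eta+F(x)-F(w).
\]
Nearby points of the path have equal or adjacent images under $\nu$. Return $\nu$ of the endpoint. Computing it has price $\Ot(n^q)$, which is within the budget by \eqref{eq:balance}.
\end{proof}

\begin{lemma}[Fractal sampling]\label{lem:sample}
At expected price $\Ot(Y)$ one can find a vertex $w_0$ such that, with probability at least $0.9$, the set $Z=\{v:\Fh(v)<\Fh(w_0)\}$ has $\cH(Z)<M$.
\end{lemma}
\begin{proof}
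Retain the root, and retain each child of a retained block independently with probability $\vartheta=2^{-(d-q)}$. The expected number of retained blocks of side $u$ is $(n/u)^q$. The retained vertices therefore have expected price at most $(k+1)n^q$.

Fix $A\subseteq V$. Let $P(Q)$ be the probability that a vertex of $A\cap Q$ is retained, given that $Q$ is. Let $x(Q)=\cH(A\cap Q)/\ell(Q)^{d-q}$. We claim that $P(Q)\ge x(Q)/(j+1)$ when $\ell(Q)=2^j$. This is clear for $j=0$. For $j\ge1$ we have $x(Q)\le\min\{1,\vartheta\sum x(Q')\}$, where $Q'$ runs over the children. By induction $z:=\vartheta\sum P(Q')\ge x(Q)/j$, so
\[
P(Q)\ge1-e^{-z}\ge\frac z{1+z}\ge\frac{x(Q)}{j+1}.
\]

Hence $\lceil3(k+1)n^{d-q}/M\rceil$ independent repetitions hit any fixed set with $\cH(A)\ge M$ with probability at least $0.9$. Their expected price is $\Ot(Y)$. Let $w_0$ minimize $\Fh$ over the retained vertices and the origin. Order $V$ by increasing $\Fh$, and take for $A$ the shortest initial segment with $\cH(A)\ge M$. If $A$ is hit, then $Z$ is a shorter initial segment. If there is no such $A$, the claim is trivial.
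\end{proof}

The set $Z$ may have too many vertices to list. We enclose it without looking inside its dense parts.

\begin{lemma}[Enclosure]\label{lem:enclose}
Suppose $\cH(Z)<M$ and a vertex $w\in Z$ is given. At price $\Ot(Y)$ one can find a family of blocks with $\sum\ell(Q)^{d-1}=\Ot(Y)$ and evaluate all their shells, such that their union $U$ contains $w$ and $\partial U\cap Z=\emptyset$.
\end{lemma}
\begin{proof}
Maintain a set $P\subseteq Z$, initially $\{w\}$. Call a block \emph{full} if $|P\cap Q|\ge\ell(Q)^{d-q}$, and let $U$ be the union of the full blocks. Evaluate the shell of every full block. While one of these shells contains a vertex of $Z\setminus U$, add that vertex to $P$ and repeat. At termination $w\in U$ and $\partial U\cap Z=\emptyset$.

No vertex is added inside a full block, so $|P\cap Q|\le2\ell(Q)^{d-q}$ for every block. Thus $|P|\le2\cH(Z)<2M$. Every full block has side at most $2u_0$, and $\sum_{\rm full}\ell(Q)^{d-q}\le2(k+1)M$. With \eqref{eq:balance} this gives
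\begin{equation}\label{eq:full}
\sum_{\rm full}\ell(Q)=\Ot(M),\qquad\sum_{\rm full}\ell(Q)^{d-1}=\Ot(Y).
\end{equation}

Let $N_u$ count the blocks of side $u$ that meet an evaluated shell. It suffices to show $N_uu^q=\Ot(Y)$. If $u>u_0$, then $N_uu^q\le n^du^{q-d}\le Y$. For $u\le u_0$ the bound follows from \eqref{eq:balance}, \eqref{eq:full} and
\begin{equation}\label{eq:count}
N_u\lesssim1+\sum_{{\rm full},\ \ell(Q)\ge u}\Big(\frac{\ell(Q)}u\Big)^{d-1}+\sum_{{\rm full},\ \ell(Q)<u}\frac{\ell(Q)}u .
\end{equation}

To prove \eqref{eq:count}, call a full block large if its side is at least $u$, and small otherwise. The first sum accounts for the shells of large blocks. The shell of a small block lies within $2u$ grid steps of $P$, so it remains to count the blocks of side $u$ that meet $P$.

Take $v_1\in P$. If $v_i\ne w$, then $v_i$ was found in the shell of a full block $Q_i$. Let $v_{i+1}$ be the vertex whose addition made $Q_i$ full. It was added before $v_i$ and lies within $2\ell(Q_i)$ steps of it. In particular the $Q_i$ are distinct. Follow this chain until it reaches $w$, or meets a large block, or has met small blocks of total side at least $u$. In each case these objects lie within $\mathcal O(u)$ steps of $v_1$; in the second case so does a vertex of the large shell. The three cases are counted by the three terms of \eqref{eq:count}.
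\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The algorithm stops as soon as $\mathrm{Descend}$ returns a stationary point. Call $(U,w)$ a \emph{trap} if $w\in U$ and $\Fh>\Fh(w)+\eta$ on $\partial U$. Compute $w_0$ by Lemma~\ref{lem:sample}, then $w=\mathrm{Descend}(w_0)$, and then $U$ by Lemma~\ref{lem:enclose}. This gives a trap, together with a family of blocks whose union is $U$.

Given such a trap and family, evaluate the shells of the blocks. Let $w_1$ minimize $\Fh$ among $w$ and the shell vertices that lie in $U$. Every shell vertex then has $\Fh\ge\Fh(w_1)$. Let $w_2=\mathrm{Descend}(w_1)$. The chain in Lemma~\ref{lem:descent} cannot meet $\partial U$, so $w_2$ lies in some block $Q$ of the family, and $(Q,w_2)$ is a trap. Repeat with the children of $Q$ as the family.

In a trap consisting of one vertex, $\mathrm{Descend}$ must return a stationary point. So at most $k+3$ calls are made. Each round after the first has price $\Ot(\ell(Q)^{d-1}+n^q)=\Ot(Y)$. The total number of queries is
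\[
\Ot\big((\bar\sigma/h)^qY+\bar\sigma^qh^2\big)=\Ot(\bar\sigma^qR^{\beta_+}).
\]
Abort if a large constant multiple of this budget is exceeded. By Markov's inequality for the sampling price and a union bound, the algorithm succeeds with probability at least $0.7$.
\end{proof}

\paragraph{Discussion.} From noisy gradients, evaluating $F$ on a whole $q$-dimensional fractal costs about as much as evaluating one difference of values across the cube. Such a fractal detects a set through its $(d-q)$-dimensional content $\cH$. This is how the tail index interacts with the dimension.

\paragraph{Comparison to prior work.} The last stage is the cut-and-flow method of \cite{BM}. The gain comes from applying it to the small set $U$ instead of the whole cube. The constants are exponential in $d$, so the theorem concerns oracle complexity rather than a practical method.

\section{Lower Bound}
\begin{tcolorbox}
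\begin{theorem}\label{thm:lower}
Let $d\ge5q+9$. There is $c>0$ such that for $\varepsilon\le cLD$, under Assumption~\ref{ass:noise} and also for the exact oracle,
\[
T(\varepsilon)=\widetilde\Omega\Big(\Big(1+\frac\sigma\varepsilon\Big)^{q}\Big(\frac{LD}\varepsilon\Big)^{\beta_-}\Big).
\]
\end{theorem}
\end{tcolorbox}

A smooth valley of depth $H$ has width at least of order $\sqrt H$, so an algorithm can follow it in long strides. To prevent this, we replace stretches of the valley by \emph{rooms} whose floors slope backwards. Each room contains a smaller copy of the whole construction, which leads to a hidden door. A room must have enough surface to hide its door, and must be small enough to stay hidden itself. These requirements correspond to Lemmas~\ref{lem:enclose} and~\ref{lem:sample}. We build the valley in a long cylinder and coil the cylinder into the cube.

\subsection{The Hard Instance}
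\paragraph{Scales.} Let $m=d-1$, and define $\mu$ and $\rho$ by
\[
m\mu=\frac m2+s+\frac q2,\qquad
m\rho=\frac d{\beta_-}-1=\frac d2+q+1-\frac{(q-1)_+(s+q/2)}m .
\]
The condition $d\ge5q+9$ gives $s\ge5/7$ and $(q-1)_+/m\le1/5$. Hence
\[
m(\rho-\tfrac12)\ge1+\tfrac q2,\qquad \tfrac12<\mu<\rho\le\tfrac1{2s}<s<1 .
\]
Fix a large constant $M_0$. Until the proof of the theorem, implied constants do not depend on $M_0$. For large $H$ put $H_j=H^{s^{J-j}}$ for $0\le j\le J$, where $J$ is the largest integer for which $H_0\ge M_0$. Then $J=\mathcal O(\log\log H)$ and $H_0\le M_0^{1/s}$. Set
\[
a_j=16\sqrt{H_j},\qquad r_j=H_j^\mu,\qquad R_j=H_j^\rho,\qquad
w_j=\begin{cases}2r_j,&q\ge2,\\4a_j,&q=0.\end{cases}
\]
We have $2R_{j-1}\le a_j/8$. For large $M_0$, each of $a_{j-1},a_j,r_j,R_j,H_{j-1},H_j$ is at most $1/100$ of the next. Comparing exponents gives
\begin{equation}\label{eq:vis}
\frac{a_j^{m+q}}{r_j^m}\lesssim\frac1{H_{j-1}},\qquad
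\frac{a_j^{m+q}}{R_j^m}\lesssim\frac1{H_j},\qquad
\frac{r_j^m\,w_j^{1-q}H_j^q}{R_j^m\,H_{j-1}}\lesssim\frac1{H_j}.
\end{equation}

\paragraph{Coordinates.} Put $b=2R_J$. Write points of $\R^d$ as $z=(z_\perp,z_d)$, and call $z_d$ the height. The next lemma is proved in Appendix~\ref{app:coil}.

\begin{lemma}\label{lem:coil}
There are a cube $\cX=[0,\bar R]^d$ with $\bar R\asymp H^{1/\beta_-}$, a number $G\ge1$ with $G\asymp H/\bar R$, and a smooth unit-speed curve $\Gamma:I\to\cX$ with $[0,H]\subset I\subset[-H,\mathcal O(H)]$, with the following properties.
\begin{enumerate}
\item[(i)] The curve runs from the bottom face to the top face and is vertical near both. Its height satisfies $\Gamma_d'\ge1/G$, with equality on $[0,H]$.
\item[(ii)] There is an orthonormal normal frame $e_1,\dots,e_m$ for which $\Psi(\tau,y)=\Gamma(\tau)+\sum_iy_ie_i(\tau)$ embeds $I\times\{\|y\|\le3b\}$ in $\cX$. Only the two end discs meet the boundary.
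\item[(iii)] The derivative $\partial_\tau\Psi$ equals $\Gamma'$ times a factor in $[\frac12,\frac32]$, and the second derivatives of $\Psi$ are $\mathcal O(1/b)$.
\end{enumerate}
\end{lemma}

We call $\tau$ the \emph{time}, and split $y=(y',y'')\in\R^{m-1}\times\R$. The function $A(\tau)=G\Gamma_d(\tau)$ satisfies
\[
0\le A\lesssim H,\qquad 1\le A'\le G\lesssim\sqrt H,\qquad |A''|\lesssim1,\qquad A'=1\text{ on }[0,H].
\]

\paragraph{Profiles.} Let $\zeta(t)=3t^2-2t^3$ on $[0,1]$, extended by $0$ on the left and $1$ on the right. Let $\varphi(t)=1-\zeta(t-1)$. Thus $\varphi=1$ on $[0,1]$, $\varphi=0$ on $[2,\infty)$, and
\begin{equation}\label{eq:phi}
\min\{\varphi,1-\varphi\}\le|\varphi'|^2\le12(1-\varphi).
\end{equation}
Let $\varpi(t)$ equal $0$ for $t\le0$, $t^2/2$ on $[0,1]$, and $t-\frac12$ for $t\ge1$. Put $\psi(\tau)=\tau-\varpi(\tau-H)$.

On the cylinder, the function is
\begin{equation}\label{eq:f}
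f=-\psi+(1-\Phi)E,\qquad
\Phi=\varphi\Big(\frac{\|y-c(\tau)\|}{a(\tau)}\Big),\qquad
E=A+\psi+2H-\sum_{\rm rooms}W .
\end{equation}
We call $E$ the \emph{elevation}. The support of $\Phi$ is the \emph{corridor}, with center $c$ and radius parameter $a$. A room centered at $v\in\R^m$ is a function
\[
W=B(\tau)\,\varphi\Big(\frac{\|y'-v'\|}{w'(\tau)}\Big)\varphi\Big(\frac{|y''-v''|}{w''(\tau)}\Big)
\]
during its lifetime, and zero at other times. Its \emph{plateau} is the set where both $\varphi$ factors equal $1$. Here primes on $y,v,c,e,w$ label the two coordinate groups, and dots will denote time derivatives.

\paragraph{Tracks.} Unless a formula is given, a parameter changes from one value to another by interpolation with $\zeta$ over the stated time.

A \emph{level-$j$ track}, $1\le j\le J$, lasts for time $H_j$. It starts with $a=a_j$ and with $c$ at a given base point. It consists of $K_j=\lfloor H_j/(10H_{j-1})\rfloor$ \emph{slots} of duration $5H_{j-1}$, followed by a closing move. Write $\ell=H_{j-1}$ and $r=r_j$. A slot starting at time $t$ proceeds as follows.
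\begin{enumerate}
\item Draw a \emph{site} $(v,\omega)$, with $v$ uniform in the ball of radius $R_j$ about the base point and $\omega$ uniform in $[0,\ell]$. The corridor \emph{moves} to $v$ in time $\ell$, and rests until $t_1=t+\ell+\omega$.
\item At time $t_1$ a room centered at $v$ appears, with $w'=w''=a_j/4$. Its depth $B$ is chosen so that $E(t_1,v)=H_{j-1}$. The parameter $a$ then shrinks to $a_{j-1}$ in time $\ell$.
\item Run a level-$(j-1)$ track with base point $v$. If $j=1$, rest for time $\ell$ instead. This ends at time $t_2=t_1+2\ell$, with the corridor at some point $e$.
\item In time $r$ the room inflates to $w'=2r$ and $w''=w_j$. Draw a \emph{door} $(u,\bar\omega)$, with $u$ uniform in the ball of radius $r$ in $\R^{m-1}$ and $\bar\omega$ uniform in $[0,r]$. In a further time $r$ the corridor shifts to $e+(u,0)$. It rests until $t_3=t_2+2r+\bar\omega$.
\item In time $a_j$ the parameter $a$ returns to $a_j$. The corridor then leaves sideways:
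\[
c''(\tau)=e''+a_j\varpi\Big(\frac{\tau-t_3-a_j}{a_j}\Big)-a_j\varpi\Big(\frac{\tau-t_2-10r}{a_j}\Big).
\]
\item During $[t_2+11r,t_2+12r]$ the depth $B$ falls to zero and the room disappears. The corridor rests until the slot ends.
\end{enumerate}
For the closing move, draw an \emph{end point} uniformly in the ball of radius $R_j$ about the base point. The corridor moves there in time $\ell$ and rests until the track ends. All draws, measured relative to their base points, are independent.

We run one level-$J$ track on $[0,H]$ with base point $0$. Outside $[0,H]$ the corridor rests, and we count these times as level $J$. The separation of scales gives three facts.
\begin{enumerate}
\item[(G1)] The corridor and the rooms of a level-$j$ track stay within $2R_j$ of its base point. They therefore lie on the plateaus of all enclosing rooms, whose parameters are constant meanwhile. At any point, at most one room has a nonzero gradient.
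\item[(G2)] A room appears inside $\{\Phi=1\}$. The corridor lies on its plateau from the moment that $a\le a_j/8$ in step 2 until it reaches unit speed in step 5. It then crosses only the wall on the side $y''>v''$, and leaves the support of the room before it slows down.
\item[(G3)] If the innermost running track has level $j$, then $H_{j-1}\le E\lesssim H_j$ on the corridor. When the corridor lies on the plateau of the current room, $E\le7H_{j-1}$ on it.
\end{enumerate}
For (G3), note that the elevation of a plateau starts at $H_{j-1}$ and grows at rate $2$ until step 6.

Finally, let $z^*$ be the initial point of $\Gamma$, let $\chi=\varphi(\|y\|/b)$, and let $c_1>0$ be a small constant. Define
\begin{equation}\label{eq:F}
F(z)=\underbrace{Gz_d+2H+c_1\varpi(\|z_\perp-z^*_\perp\|)-\chi\,(Gz_d-A)}_{\text{deterministic background}}-\sum_{\rm rooms}W-\Phi E .
\end{equation}
Terms that involve $(\tau,y)=\Psi^{-1}(z)$ are zero outside the tube. For $\|y\|\le b$, the function $F$ equals $f$ plus the $c_1$ term. Let $\cT\subset\cX$ be the part of the corridor with $\tau\ge H$, and let $N_\cX$ denote the normal cone.

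\begin{lemma}\label{lem:geom}
For every outcome of the draws, $\nabla F$ is $\mathcal O(1)$-Lipschitz and
\[
\dist\big(0,\nabla F(z)+N_\cX(z)\big)\gtrsim1\qquad\text{for all }z\in\cX\setminus\cT .
\]
Moreover, $\|\nabla W\|\lesssim H_j/w''(\tau)$ for a room of a level-$j$ slot, and $\|\nabla(\Phi E)\|\lesssim a(\tau)$. When a room appears, the time derivatives of these terms are taken from the right.
\end{lemma}
\begin{proof}
\emph{Smoothness.} At level $j$, all centers and radii have speed $\mathcal O(1)$ and acceleration $\mathcal O(1/a_j)$. A room has depth $\mathcal O(H_j)$, has $a_j/4\le w''\le w'\le2r_j$, and fades over time $r_j$. Its Hessian is therefore $\mathcal O(1)$ almost everywhere, and its gradient is $\mathcal O(H_j/w'')$.

On the corridor we have $E\lesssim a^2$ and $\|\nabla E\|\lesssim a$. This follows from (G3) and the previous bound if $a\ge a_j/8$, and from (G2) and (G3) otherwise. Also $\|\nabla\Phi\|\lesssim1/a$ and $\|\nabla^2\Phi\|\lesssim1/a^2$. So $\Phi E$ has gradient $\mathcal O(a)$ and Hessian $\mathcal O(1)$. All parameters are $C^1$, and $E$ jumps only inside $\{\Phi=1\}$. Hence $f$ is $C^1$.

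These gradients are $\mathcal O(\sqrt H)=\mathcal O(b)$, so composition with $\Psi^{-1}$ preserves the bounds. The term $\chi(Gz_d-A)$ has Hessian $\mathcal O(G/b)=\mathcal O(1)$.

\emph{The gradient of $f$ away from $\cT$.} Where $\Phi=1$ we have $\partial_\tau f=-1$. Where $\Phi=0$ we have $f=A+2H-\sum W$. There, take the innermost room whose support contains the point, and differentiate along the bounded vector
\[
X=\Big(1,\ \frac{\dot w'}{w'}(y'-v'),\ \frac{\dot w''}{w''}(y''-v'')\Big).
\]
If there is no such room, take $X=(1,0)$. The $\varphi$ factors are constant along $X$ and $\dot B\le0$, so $Xf\ge1$.

Where $0<\Phi<1$, use the bounded vector $X=(1,\dot c+\frac{\dot a}a(y-c))$, for which $X\Phi=0$. Let $\partial_{\rm rad}$ be the unit derivative in the direction of $y-c$. Then
\[
Xf=-1+(1-\Phi)XE,\qquad \partial_{\rm rad}f=|\varphi'|E/a+(1-\Phi)\partial_{\rm rad}E .
\]

In step 2 the room and the corridor are concentric, so $\partial_{\rm rad}E\ge0$. As $E\ge a$, we get $\partial_{\rm rad}f\ge|\varphi'|$ and $Xf=1-2\Phi+\mathcal O(\partial_{\rm rad}f)$. By \eqref{eq:phi}, either $|1-2\Phi|\ge\frac12$ or $|\varphi'|\ge\frac12$. Thus $\|\nabla f\|\gtrsim1$.

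At all other times there is a number $g\ge0$ with
\[
XE=2+g,\qquad|\partial_{\rm rad}E|\le g,\qquad g^2\lesssim E .
\]
For $\tau<0$ take $g=A'-1$. While the corridor crosses the wall in step 5, take $g=\partial_{y''}E$. The last bound then follows from \eqref{eq:phi}, $B\lesssim w_j^2$ and $E\ge B-W$. Otherwise take $g=0$.

Suppose now that $|Xf|\le\frac12$. Then $\frac12\le(1-\Phi)(2+g)\le\frac32$. Hence $\Phi\ge\frac14$ and $1-\Phi\gtrsim E^{-1/2}$, so $|\varphi'|\gtrsim E^{-1/4}$. By (G3),
\[
\partial_{\rm rad}f+\tfrac32\gtrsim E^{3/4}/a\gtrsim H_j^{3s/4-1/2}.
\]
Since $s>2/3$, this gives $\partial_{\rm rad}f\ge1$ for large $M_0$.

\emph{The rest of the cube.} Omit the $c_1$ term for the moment. For $b\le\|y\|\le3b$ we have $F=2H+\chi A+(1-\chi)Gz_d$, so $\partial_\tau F\ge A'/2\ge\frac12$ by Lemma~\ref{lem:coil}. Outside the tube, $\partial_dF=G$. A small $c_1$ preserves all these bounds, which proves the claim at interior points.

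Let $z\notin\cT$ be a boundary point and let $\mathbf n\in N_\cX(z)$. Off the bottom face, $\partial_dF=G$ and $\mathbf n_d\ge0$. On the bottom face with $\|z-z^*\|\le1$, we have $\partial_dF=-1$ and $\mathbf n_d\le0$. Elsewhere on the bottom face, the derivative of $F$ in the unit direction of $z-z^*$ is at least $c_1$, and $\langle\mathbf n,z-z^*\rangle\ge0$. In each case $\|\nabla F(z)+\mathbf n\|\ge c_1$.
\end{proof}

\subsection{The Oracle and the Progress of an Algorithm}
We split the random part of \eqref{eq:F} into \emph{terms}. Each room is one term. The function $\Phi E$ is cut along half-open time intervals into the following terms:
\begin{itemize}
\item the part with $\tau<0$;
\item each move, where a closing move includes the rest that follows it;
\item for each slot, the remainder of steps 1 and 2, together with step 3 if $j=1$;
\item for each slot, its \emph{exit}, consisting of steps 4--6.
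\end{itemize}
The \emph{steepness} $\gamma\ge1$ of a term at time $\tau$ is $H_j/w''(\tau)$ for a room, and $a(\tau)$ for a part of the corridor.

Fix $\theta\in(0,1]$. For each query $z$ the oracle draws $\xi$ uniformly from $[0,1]$. A term is \emph{triggered} if it is present at the time $\tau$ of $z$, its support contains $z$, and
\[
\xi\le\pi:=\min\{1,\theta\gamma^q\}.
\]
The oracle returns the gradient of the background, minus $1/\pi$ times the gradient of each triggered term. This is unbiased. At most two terms have a nonzero gradient at any point. By Lemma~\ref{lem:geom}, a term with $\pi<1$ has central $p$-th moment $\mathcal O(\gamma^p\pi^{1-p})=\mathcal O(\theta^{1-p})$. So Assumption~\ref{ass:noise} holds with noise level $\mathcal O(\theta^{-1/q})$, and there is no noise if $\theta=1$. For the exact oracle take $\theta=1$, and return the value as well.

List the draws in their order of construction. The \emph{index} of a draw is the number of level-$1$ doors up to and including it. An exit has the index of its door, and a closing move has the index of its end point. The other terms of a slot have the index of its site, and the part with $\tau<0$ has index $0$. A term of index $k$ is determined by the draws of index at most $k$.

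A level-$j$ track contains $n_j=K_1\cdots K_j$ level-$1$ doors. With $n_0=1$,
\begin{equation}\label{eq:n}
20^{-j}H_j/H_0\le n_j\le H_j/H_0 .
\end{equation}

Fix $0\le k<n_J$, and call draws and terms of index greater than $k$ \emph{hidden}. The slot of the $(k+1)$-st level-$1$ door is \emph{current}, and so are all tracks and slots that enclose it. Their sites and time intervals are not hidden, but their doors and end points are. The exit of the current level-$1$ slot and the move that follows it are called \emph{exempt}. These two terms have index $k+1$ and steepness at most $a_1$.

Let $\Delta_k(z,\xi)$ be the largest value of $(\text{index}-k)$ among the triggered terms that are hidden and not exempt. Set it to zero if there are none.

\begin{lemma}\label{lem:jump}
For every fixed $z$, conditionally on the draws of index at most $k$, we have $\E\,\Delta_k(z,\xi)\lesssim\theta/H_0$.
\end{lemma}
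\begin{proof}
We may assume $z=\Psi(\tau,y)$ with $\tau\ge0$. Let $j$ be the lowest level whose current track contains the time $\tau$, with $j=J$ if $\tau\ge H$. Every hidden term present at time $\tau$ belongs to this track. There are two kinds.

\emph{Case I: the exit of the current level-$j$ slot, and the following move.} These have index at most $k+n_{j-1}$. They are exempt if $j=1$, so let $j\ge2$.

Before $t_3$ we have $a=a_{j-1}$, and the center is $e$ plus a displacement independent of $e$. The end point $e$ is hidden and has density $\mathcal O(R_{j-1}^{-m})$. This part is triggered with probability $\mathcal O(\theta a_{j-1}^{m+q}/R_{j-1}^m)$.

From $t_3$ to the end of the slot, the center is within $\mathcal O(a_j)$ of
\[
e+\big(u,\ \min\{\tau,t_2+10r_j\}-t_3\big).
\]
Given $e$, this vector has density $\mathcal O(r_j^{-m})$, because the door is hidden. During the following move, the center is a fixed convex combination of two independent points. One is the final position of the exit, with density $\mathcal O(r_j^{-m})$. The other is a fresh point, with density $\mathcal O(R_j^{-m})$. One coefficient is at least $\frac12$, so the combination has density $\mathcal O(r_j^{-m})$. These parts are triggered with probability $\mathcal O(\theta a_j^{m+q}/r_j^m)$.

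By \eqref{eq:vis}, Case I has total probability $\mathcal O(\theta/H_{j-1})$.

\emph{Case II: all later terms of the track.} These have index at most $k+n_j$. The time $\tau$ determines one later slot, or the closing move. During a level-$j$ move, the center is a fixed convex combination of two independent points of density $\mathcal O(R_j^{-m})$. During the remainder of a slot, it is the hidden point $v$ plus a displacement independent of $v$. All lower-level rooms of the slot, and its own room before time $t_2$, lie within $a_j$ of $v$. All these terms have steepness $\mathcal O(a_j)$. So one of them is triggered with probability $\mathcal O(\theta a_j^{m+q}/R_j^m)$.

It remains to consider the slot's room during $[t_2,t_2+12r_j]$. Its support and steepness are deterministic up to translation by $(\omega,v)$, which has density $\mathcal O(H_{j-1}^{-1}R_j^{-m})$. It is therefore triggered with probability at most a constant times
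\[
\frac{\theta}{H_{j-1}R_j^m}\int_{t_2}^{t_2+12r_j}(w')^{m-1}w''\Big(\frac{H_j}{w''}\Big)^q\,dt
\ \lesssim\ \theta\,\frac{r_j^m\,w_j^{1-q}H_j^q}{H_{j-1}R_j^m}.
\]
The integrand is largest after inflation: this is clear for $q=0$, and for $q\ge2$ we have $w'=w''$ and $m\ge q$. By \eqref{eq:vis}, Case II has total probability $\mathcal O(\theta/H_j)$.

Altogether $\E\,\Delta_k\lesssim\theta(n_{j-1}/H_{j-1}+n_j/H_j)$, and \eqref{eq:n} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider an algorithm with queries $z_1,\dots,z_T$, and let $\xi_1,\dots,\xi_T$ be the oracle's samples. Put $n=n_J$ and $\theta_0=\min\{1,\theta a_1^q\}\ge\theta$. Define a counter as follows. Let $\kappa_0=0$. Let $\kappa_t$ be the maximum of $\kappa_{t-1}+\mathbf 1\{\xi_t\le\theta_0\}$ and the indices triggered by query $t$, capped at $n$. An exempt term can be triggered only if $\xi_t\le\theta_0$. Hence
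\begin{equation}\label{eq:inc}
\kappa_t-\kappa_{t-1}\le\mathbf 1\{\xi_t\le\theta_0\}+\sum_{k<n}\mathbf 1\{\kappa_{t-1}=k\}\,\Delta_k(z_t,\xi_t).
\end{equation}

For each $k<n$, consider the run with the same seed and samples in which all terms of index greater than $k$ are deleted from the oracle. Denote its queries by $z_t^k$, and its counter, computed from the remaining terms, by $\kappa_t^k$. This run is independent of the draws of index greater than $k$.

If $\kappa_{t-1}\le k$, then no deleted term has been triggered in the true run. In that case $z_t=z^k_t$ and $\kappa_{t-1}=\kappa_{t-1}^k$. The $k$-th summand in \eqref{eq:inc} is thus at most $\mathbf 1\{\kappa^k_{t-1}=k\}\Delta_k(z^k_t,\xi_t)$. By Lemma~\ref{lem:jump}, its expectation is $\mathcal O(\theta/H_0)\Pr(\kappa^k_{t-1}=k)$. The counter leaves the value $k$ with probability at least $\theta_0$ at each step, so $\sum_t\Pr(\kappa_{t-1}^k=k)\le1/\theta_0$. Summing \eqref{eq:inc} gives
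\[
\E\,\kappa_T\le\theta_0T+\mathcal O(n/H_0).
\]

If $\kappa_T<n$, the output equals that of the run with $k=n-1$. That output is independent of the end point of the level-$J$ track. It lies within distance $1$ of $\cT$ with probability $\mathcal O((a_J/R_J)^m)=\mathcal O(1/H_0)$. Now fix $M_0$ large enough. By Markov's inequality, if $T\le n/(4\theta_0)$, the true output lies within distance $1$ of $\cT$ with probability at most $\frac12$.

Divide $F$ by a constant to make it $1$-smooth. By Lemmas~\ref{lem:geom} and~\ref{lem:S}, there is a constant $c_0\in(0,1]$ such that every $c_0$-stationary point lies within distance $1$ of $\cT$.

Finally, rescale to $x\mapsto L\lambda^2F(x/\lambda)$ on $[0,D]^d$, where $\lambda=D/\bar R$. This function is $L$-smooth. Gradients, noise and $\sqrt\cS$ are all multiplied by $L\lambda$. Choose $H\asymp(LD/\varepsilon)^{\beta_-}$ so that $\varepsilon/c_0\le L\lambda\lesssim\varepsilon$. In the stochastic case take $\theta=\min\{1,C(\varepsilon/\sigma)^q\}$, with $C$ large enough for Assumption~\ref{ass:noise} to hold. By \eqref{eq:n},
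\[
\frac n{4\theta_0}\gtrsim20^{-J}H\Big(1+\frac\sigma\varepsilon\Big)^q ,
\]
and $20^J$ is at most a power of $\log H$. An algorithm with at most $n/(4\theta_0)$ queries succeeds with probability at most $\frac12$ on average over the draws, and hence on some fixed instance.
\end{proof}

\paragraph{Discussion.} With the exact oracle an inflated room is a thin slab. Its volume, measured in cells of side $\sqrt{H_j}$, is comparable to the number of possible doors. Nothing is lost by using many rooms instead of one, and the two exponents coincide. With noise, a round room with gentle walls is harder to detect than a slab. Its content scales as $r^{d-q}$ while its surface scales as $r^{d-1}$. Using $H^{1-s}$ rooms then loses a small factor, which is the whole difference between $\beta(s)$ and $\beta(1)$.

\paragraph{Comparison to prior work.} The bounded-domain bound $\Omega(\varepsilon^{-3})$ of \cite{FHL} concerns SGD and already holds for $d=1$. For $p=2$ and $d\ge19$, Theorem~\ref{thm:lower} gives a larger exponent for all algorithms. It also rules out every bound of the form $C(d)\,\varepsilon^{-q-2+\delta}$ with $\delta>0$ independent of $d$, however fast $C(d)$ grows.

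\section*{Conclusion}
We determined the randomized complexity of finding stationary points on the cube, up to logarithms, for exact oracles in every dimension $d\ge9$. Under heavy-tailed gradient noise we determined its exponent within $0.005$ for $d\ge5q+9$. We did not close that last gap, and we do not know whether either endpoint is the true exponent. Smaller dimensions and the transition between the two oracles for $\sigma\ll LD$ also remain to be understood.

\appendix
\section{Useful Lemmas}
\begin{lemma}\label{lem:S}
Let $L=1$. For $x\in\cX$ and $g\in\R^d$ put $x^+=\Pi_\cX(x-g)$ and
\[
\cS(x;g)=\max_{y\in\cX}\{2\langle g,x-y\rangle-\|x-y\|^2\}.
\]
Then $\cS(x;g)\ge\|x-x^+\|^2$, and $\sqrt{\cS(x;g)}$ is $1$-Lipschitz in $g$. If $g=\nabla F(x)$, then $\cS(x;g)=\cS(x)$ and
\[
\tfrac12\dist\big(0,\nabla F(x^+)+N_\cX(x^+)\big)\le\sqrt{\cS(x)}\le\dist\big(0,\nabla F(x)+N_\cX(x)\big).
\]
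\end{lemma}
\begin{proof}
The maximum is attained only at $x^+$, and the projection inequality gives $\langle g,x-x^+\rangle\ge\|x-x^+\|^2$. This proves the first claim. The gradient of $\cS(x;\cdot)$ is $2(x-x^+)$, of norm at most $2\sqrt{\cS(x;g)}$. This proves the second. The left inequality follows from $x-g-x^+\in N_\cX(x^+)$ and smoothness. For the right inequality, every $\mathbf n\in N_\cX(x)$ satisfies $\langle g,x-y\rangle\le\langle g+\mathbf n,x-y\rangle$ on $\cX$, so $\cS(x;g)\le\|g+\mathbf n\|^2$.
\end{proof}

\begin{lemma}[Median of means]\label{lem:mom}
Let $Z$ be a real random variable with $\E|Z-\E Z|^p\le\varsigma^p$, and let $\delta\le\frac12$. Then $\mathcal O((1+(\varsigma/\eta)^q)\log(1/\delta))$ independent copies suffice to estimate $\E Z$ within $\eta$ with probability $1-\delta$.
\end{lemma}
\begin{proof}
The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum_i X_i|^p\le2\sum_i\E|X_i|^p$ for independent centered variables and $1\le p\le2$. So a mean of $\mathcal O(1+(\varsigma/\eta)^q)$ copies is within $\eta$ of $\E Z$ with probability at least $3/4$. Take the median of $\mathcal O(\log(1/\delta))$ such means and apply Hoeffding's inequality.
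\end{proof}

\section{Missing Proof}\label{app:coil}
\begin{proof}[Proof of Lemma~\ref{lem:coil}]
Let $N$ be the smallest even integer with $N^d\ge H/b$, and let $C$ be a large constant. The grid graph $\{1,\dots,N\}^m$ has a Hamiltonian cycle. Draw it horizontally with mesh $Cb$, and round each corner with one fixed smooth arc, scaled to size $Cb/10$.

Starting at the midpoint of an edge, traverse this cycle $N$ times while rising uniformly by $Cb$ per turn. Parametrize the resulting helix by arc length from $\tau=0$. Its length is at least $H$ and is $\mathcal O(H)$. Its height has a constant derivative $1/G$, with $G\asymp N^m$.

At each end, bend the curve smoothly to the vertical over arc length $Cb/10$, within the vertical plane of that edge. Extend it straight down at the start, and straight up at the end, to the faces of a concentric cube of side $\bar R=(N+4)Cb$. Then
\[
\bar R\asymp(Hb^m)^{1/d}\asymp H^{(1+m\rho)/d}=H^{1/\beta_-},\qquad G\asymp H/\bar R ,
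\]
and (i) holds.

With constants independent of $C$, we have $\|\Gamma''\|\lesssim1/(Cb)$ and $\|\Gamma'''\|\lesssim1/(Cb)^2$. Also $\|\Gamma(\tau)-\Gamma(\bar\tau)\|\gtrsim\min\{|\tau-\bar\tau|,Cb\}$. For large $C$, the normal discs of radius $3b$ are therefore disjoint, and only the end discs meet the boundary of the cube.

Transport an orthonormal normal frame by $e_i'=-\langle\Gamma'',e_i\rangle\Gamma'$. Then
\[
\partial_\tau\Psi=\Big(1-\Big\langle\Gamma'',\sum_iy_ie_i\Big\rangle\Big)\Gamma',\qquad\partial_{y_i}\Psi=e_i ,
\]
which gives (ii) and (iii).
\end{proof}

\end{document}
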